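\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spp}{supp}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{The Davenport constant up to an absolute factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Davenport constant $\DD(G)$ of a finite abelian group with invariant factors
$n_1,\ldots,n_r$ is at least $\DD^*(G)=1+\sum(n_i-1)$, and the difference is known
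to be unbounded even in fixed rank. We prove that $\DD(G)\le 10\,\DD^*(G)-9$ for
every $G$. We also determine the little cross number of every $G$ up to a factor $11$.
We regard a sequence as a code, that is, as a finite subgroup of $(\R/\Z)^N$, and show
that its subsums fill the group when all subcodes have large support.
The proof combines greedy orderings with a vanishing theorem on the toric variety of the code.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Terminologies}
Let $G=C_{n_1}\oplus\cdots\oplus C_{n_r}$ with $1<n_1\mid\cdots\mid n_r$, and let
$S=(g_1,\ldots,g_N)$ be a sequence in $G$. Its \emph{subsums} are the elements
$\sum_{i\in J}g_i$ with $J\subset[N]=\{1,\ldots,N\}$. We call $S$ \emph{zero-sum free}
if only $J=\emptyset$ gives $0$. Among zero-sum free sequences, let $\dd(G)$ be the largest
length and $\kk(G)$ the largest value of $\sum_i1/\ord(g_i)$. Then $\DD(G)=\dd(G)+1$ is
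the \emph{Davenport constant} and $\kk(G)$ is the \emph{little cross number}.

Write also $G=\bigoplus_jC_{q_j}$ with prime powers $q_j$. Repeating the elements of a basis gives
$$\dd(G)\ge\dd^*(G):=\sum_i(n_i-1),\qquad \kk(G)\ge\kk^*(G):=\sum_j\frac{q_j-1}{q_j}.$$
Put $\DD^*(G)=\dd^*(G)+1$. The book \cite{GH} explains the arithmetic meaning of these invariants.

\subsection{Main Results}
One has $\DD(G)=\DD^*(G)$ for $p$-groups and in rank at most two \cite{Ol}, but not in general.
Two long-standing conjectures on the error were recently refuted. Wang \cite{Wa} showed that
$\DD(G)-\DD^*(G)$ is unbounded in each rank $r\ge5$. Gao, Geroldinger, Wang and Zeng \cite{GGWZ}
showed that $\DD(C_n^r)>\DD^*(C_n^r)$ for some $r$ whenever $n>1$ is not a prime power.
The order of magnitude of $\DD(G)$ is left open by these works.

\begin{problem}\label{prob}
Is $\DD(G)/\DD^*(G)$ bounded as $G$ ranges over all finite abelian groups?
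\end{problem}

The classical upper bound is
$$\DD(G)\le n_r\bigl(1+\log(|G|/n_r)\bigr),$$
due to van Emde Boas and Kruyswijk \cite{EK}; see also \cite{AGP}. It is about $rn\log n$
for $C_n^r$. For $C_2^{r-1}\oplus C_{2r}$ it is quadratic in $r$, while $\DD^*$ is linear.
A theorem of Alon and Dubiner \cite{AD} bounds the ratio by $(cr\log r)^r$ for $r\ge2$.
For fixed $r$, Girard \cite{Gi18} proved $\DD(C_n^r)\sim rn$, and the exact value for
large $n$ is found in \cite{GGWZ}. Liu \cite{Li26} treats $H\oplus C_2^r$ for a $p$-group $H$
of odd order. For the cross number, one knows $\kk(G)\le\log|G|$ (see \cite{GH}), and
Girard \cite{Gi09} bounded $\kk(G)/\kk^*(G)$ in terms of the rank.

We answer Problem \ref{prob} affirmatively, together with its analogue for $\kk$.

\begin{theorem}[Main Result 1]\label{main1}
Every finite abelian group $G$ satisfies
$$\dd(G)\le10\,\dd^*(G)\qquad\text{and}\qquad\kk(G)\le11\,\kk^*(G).$$
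In particular, $\DD^*(G)\le\DD(G)\le10\,\DD^*(G)-9$.
\end{theorem}

The method reaches every element of the group, and not only zero.

\begin{theorem}[Main Result 2]\label{main2}
Suppose that, for each subgroup $H\subset G$, at least $10\,\dd^*(G/H)$ terms of $S$ lie
outside $H$. Then every element of $G$ is a subsum of $S$.
\end{theorem}

For example, if $G$ has exponent $n$, the hypothesis holds for a concatenation of any
$10(n-1)$ generating sets. Indeed, each of them has at least $\operatorname{rank}(G/H)$
terms outside $H$. For prime $n$ this is the setting of the additive basis problem
\cite{JLPT,ALM}; here $n$ is arbitrary.

\subsection{Codes and boxes}
Higashitani \cite{Hi}, building on \cite{BH,Ni}, replaces a lattice simplex by a finite
subgroup of a real torus. He treats this subgroup as a code and bounds its length by a greedy
choice. A sequence can be described in the same language of codes: put
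$$\Lambda_S=\{(\chi(g_1),\ldots,\chi(g_N)):\chi\in\operatorname{Hom}(G,\R/\Z)\},\qquad
L=\Bigl\{x\in\Z^N:\sum_ix_ig_i=0\Bigr\}.$$
The lattice $L$ is the annihilator of $\Lambda_S$. If $S$ generates $G$, the hypothesis of
Theorem \ref{main2} says that $|\spp(\Lambda')|\ge10\,\dd^*(\Lambda')$ for every subgroup
$\Lambda'\subset\Lambda_S$. Here $\spp(\Lambda')$ is the set of coordinates that do not vanish
identically on $\Lambda'$.

For an ordering $\tau$ of $[N]$, let $d_i^\tau$ be the order of $g_i$ modulo the subgroup
generated by the terms preceding it. The box $\prod_i[0,d_i^\tau)$ is a fundamental domain of $L$.
A greedy argument will give an average of these boxes with all sides at most $11/10$.
Since $11e/10<3$, the next theorem then produces vectors with entries $0$ and $1$.

\begin{theorem}\label{box}
Let $(\theta_\tau)$ be a probability distribution on the orderings of $[N]$, and put
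$\bar d_i=\sum_\tau\theta_\tau d_i^\tau$. Every open box $Q=\prod_i(\alpha_i,\beta_i)$ with
$\beta_i-\alpha_i>e\,\bar d_i$ for all $i$ contains a point of $L$.
\end{theorem}

The proof of Theorem \ref{box} borrows from birational geometry. Divisors formed from bases of
sections are due to Fujita and Odaka \cite{FO}. The function \eqref{psi} that we minimize is a
finite-dimensional relative of the $H$-invariant \cite{DS,HL}. The plan of forcing the centre of
such a minimizer to be a point, and then lifting a section, is one we recall from a 2026 OpenAI
preprint on Fujita's freeness conjecture. This attribution is from memory, and no statement of
that preprint is assumed. Our additions are Lemma \ref{key}, which keeps the constant independent
of the dimension, and the use of a separate linear series for each ordering.

\subsection{Organization}
Section \ref{sec:code} studies the numbers $d_i^\tau$ and the corresponding boxes.
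Section \ref{sec:val} collects the tools from algebraic geometry. Theorem \ref{box} is proved in
Section \ref{sec:box}, and the two main results ar deduced in Section \ref{sec:main}.
Section \ref{sec:ex} comments on the constant.

\section{Boxes associated with sequences}\label{sec:code}

Part (a) of the first lemma is known; we include a proof.

\begin{lem}\label{orders}
For every sequence in $G$ and every ordering $\tau$,
$$\text{\rm(a)}\ \sum_i(d_i^\tau-1)\le\dd^*(G),\qquad
\text{\rm(b)}\ \sum_i\frac{d_i^\tau-1}{\ord(g_i)}\le\kk^*(G).$$
\end{lem}
\begin{proof}
(a) Dividing by the first term and using induction, we only need
$\dd^*(G)-\dd^*(G/C)\ge|C|-1$ for a cyclic subgroup $C$. Let $n_1'\mid\cdots\mid n_r'$ be the
invariant factors of $G/C$, padded with ones. For each prime $p$ and $j\ge0$, the $p$-rank of
$p^j(G/C)$ is that of $p^jG$ or one less. Hence $n_i'\mid n_i$ and $n_{i-1}\mid n_i'$.
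With $m_i=n_i/n_i'$ this gives $n_i'\ge m_1\cdots m_{i-1}$, so
$\sum_in_i'(m_i-1)\ge m_1\cdots m_r-1=|C|-1$.

(b) Let $d_{i,p}$ and $o_{i,p}$ be the $p$-parts of $d_i^\tau$ and $\ord(g_i)$.
For $1\le a\le A$ and $1\le b\le B$ we have $(ab-1)/(AB)\le(a-1)/A+(b-1)/B$.
So the sum in (b) is at most $\sum_p\sum_i(d_{i,p}-1)/o_{i,p}$.
Repeat the $p$-component of each $g_i$ exactly $d_{i,p}-1$ times. The resulting sequence is
zero-sum free, as one sees from the last index occurring in a subsum.
Now apply Geroldinger's theorem that $\kk=\kk^*$ for $p$-groups \cite{Ge}, and sum over $p$.
\end{proof}

Let $n$ be the exponent of $G$, so that $n\Z^N\subset L$. Put
$$R=\bigoplus_{x\in L}\C z^x,\qquad T=\operatorname{Spec}R=(\C^*)^N/\Lambda_S,$$
where $\Lambda_S$ acts through the exponential map. For $t\in\Z_{>0}^N$ let
$$V_\tau(t)=\operatorname{span}_\C\{z^x:x\in L,\ 0\le x_i<t_id_i^\tau\text{ for all }i\}.$$
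Clearly $1\in V_\tau(t)$ and $V_\tau(t)V_\tau(t')\subset V_\tau(t+t')$.
Choose the coordinates of $x\in L$ in the order opposite to $\tau$. At each step, the possible
values of $x_i$ form one residue class modulo $d_i^\tau$. Thus $\dim V_\tau(t)=\prod_it_i$.

\begin{lem}\label{indep}
Let $Z\subset T$ be an irreducible subvariety of dimension $k$, and fix $\tau$.
There is a $k$-element set $I\subset[N]$ such that, whenever $t_i=1$ for all $i\notin I$,
no nonzero element of $V_\tau(t)$ vanishes on $Z$.
\end{lem}
\begin{proof}
We may assume that $\tau$ is the natural ordering. Let $\zeta_i$ be the restriction of $z_i$ to
an irreducible component of the preimage of $Z$ in $(\C^*)^N$. Let $I$ consist of those $i$ for
which $\zeta_i$ is transcendental over $\C(\zeta_1,\ldots,\zeta_{i-1})$. Then $|I|=k$.

Suppose that the $\zeta^x$ with $z^x\in V_\tau(t)$ satisfy a nontrivial linear relation, and take
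one with the fewest terms. It has at least two terms. Let $i$ be the last coordinate in which
its exponents do not all agree. Their $i$th entries are congruent modulo $d_i^\tau$, so $t_i>1$
and $i\in I$. After cancelling the later variables, we have a polynomial equation for $\zeta_i$
over $\C(\zeta_1,\ldots,\zeta_{i-1})$. Its coefficients must vanish, which gives a shorter relation.
\end{proof}

\begin{lem}\label{concave}
Let $\mathfrak a\subset R$ be an ideal, and let $\rho(t)$ be the dimension of the image of
$V_\tau(t)$ in $R/\mathfrak a$. On $(n\Z_{>0})^N$, the function $\rho(t)/\prod_it_i$ is
nonincreasing in each variable.
\end{lem}
\begin{proof}
Fix all variables except $t_i=ln$. Let $U$ be the image for $l=1$, and consider the unit
$u=z_i^{nd_i^\tau}$ of $R$. The image for general $l$ is $U+uU+\cdots+u^{l-1}U$.
In passing from $l$ to $l+1$, its dimension grows by
$$\dim U-\dim\bigl(U\cap(u^{-1}U+\cdots+u^{-l}U)\bigr),$$
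which is nonincreasing in $l\ge0$. So the dimension is a concave function of $l$ vanishing at $0$.
\end{proof}

\section{Valuations and vanishing}\label{sec:val}

Let $\bb$ be a finite family of nonzero elements of $R$. A \emph{log resolution} of $\bb$ is a
proper birational morphism $\pi:Y\to T$ with $Y$ smooth, together with a simple normal crossing
(snc) divisor containing the exceptional locus and the zeros of all members of $\bb$.
For a prime divisor $E\subset Y$ put $A(E)=1+\ord_EK_{Y/T}\ge1$.

A \emph{stratum} is a component $F$ of an intersection $E_1\cap\cdots\cap E_c$ of components of the
snc divisor, where $c\ge0$. Weights $a\in\R_{\ge0}^c$ define a \emph{monomial valuation} $v$ as follows.
Expand $f\in R$ at any point of $F$ in local coordinates that include equations $u_i$ of the $E_i$.
Give $u_i$ weight $a_i$ and the other coordinates weight $0$. Then $v(f)$ is the least weight of a
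monomial that occurs. The \emph{centre} of $v$ is the subvariety of $T$ defined by $\{f:v(f)>0\}$.
It contains $\pi(F)$, with equality if all $a_i>0$.

By a \emph{valuation} we always mean one obtained in this way on some $Y$. Normal crossings are
needed only near the chosen point, since blow-ups elsewhere produce them everywhere.
We use two facts from \cite[Sections 3--5]{JM}.
\begin{itemize}
\item[(V1)] The log discrepancy $A(v)=\sum_ia_iA(E_i)$ depends only on $v$.
\item[(V2)] Given a valuation $v$ and a log resolution $Y$ of $\bb$, there is a monomial valuation
$v'$ on $Y$, the retraction of $v$, with $A(v')\le A(v)$ and $v'(b)=v(b)$ for all $b\in\bb$.
\end{itemize}

\begin{lem}\label{finite}
Let $\bb$ range over the tuples of a fixed length of nonzero elements in a finite-dimensional
subspace of $R$. One can choose log resolutions of all these $\bb$ so that their strata give only
finitely many arrays $\bigl(A(E_i),\ord_{E_i}b\bigr)_{i\le c,\ b\in\bb}$.
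\end{lem}
\begin{proof}
The tuples form a variety. Let $P$ be a smooth irreducible locally closed subset of it, and take a
log resolution of the universal tuple on $T\times P$. By generic smoothness, after shrinking $P$,
all strata are smooth over $P$ and the fibres are log resolutions. The relative canonical divisor
and the divisors of the universal tuple restrict to those of the fibres, with the same
multiplicities. Noetherian induction finishes the proof.
\end{proof}

The Kawamata--Viehweg theorem \cite[Section 9.1.C]{La} states the following. Let $Y$ be smooth and
projective, $D$ an integral divisor, and $B$ an snc $\Q$-divisor with coefficients in $[0,1)$.
If $D-K_Y-B$ is ample, then $H^j(Y,D)=0$ for $j>0$. Since ampleness is an open condition,
real coefficients in $[0,1]$ are also allowed.

\begin{lem}\label{lift}
Let $D-K_Y-B$ be ample, where $B$ is snc with real coefficients in $[0,1]$.
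Let $E_1,\ldots,E_c$ have coefficient $1$ in $B$, and let $F$ be a component of their intersection.
Then $H^0(Y,D)\to H^0(F,D|_F)$ is surjective.
\end{lem}
\begin{proof}
Vanishing applied to $B-E_1$ gives $H^1(Y,D-E_1)=0$, so all sections on $E_1$ extend to $Y$.
By adjunction, the hypotheses hold on $E_1$ for $D|_{E_1}$ and $(B-E_1)|_{E_1}$.
Use induction on $c$.
\end{proof}

\section{Proof of Theorem \ref{box}}\label{sec:box}

Fix $\gamma>e$ with $\beta_i-\alpha_i>\gamma\bar d_i$ for all $i$.
For a positive multiple $s$ of $n$ put
$$\sigma=s/\gamma,\qquad\eta=(1+n/s)^N,\qquad V_\tau=V_\tau(s,\ldots,s).$$
We fix $s$ so large that
\begin{equation}\label{slarge}
\frac{s}{e\eta}-2>\sigma.
\end{equation}

\subsection{Key Lemma}
Let $v$ be a valuation with centre $Z$, and let $k=\dim Z$. Write $R_{\ge\lambda}$ and $R_{>\lambda}$
for the ideals $\{v\ge\lambda\}$ and $\{v>\lambda\}$. Their quotient is a torsion-free module over
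the coordinate ring of $Z$. For a fixed $\tau$, let $W_\lambda$ be the image of
$V_\tau\cap R_{\ge\lambda}$ in this quotient, and let $r_\lambda$ be the dimension of its span over
the function field $\C(Z)$. Only finitely many $W_\lambda$ are nonzero.

\begin{lem}[Key Lemma]\label{key}
For every $\mu\ge0$,
$$\sum_{\lambda\le\mu}r_\lambda\le\frac{\eta}{s^k}\sum_{\lambda\le\mu}\dim_\C W_\lambda.$$
\end{lem}
\begin{proof}
Define $\rho$ as in Lemma \ref{concave} with $\mathfrak a=R_{>\mu}$.
Then $\rho(s,\ldots,s)=\sum_{\lambda\le\mu}\dim W_\lambda$.
Take $I$ from Lemma \ref{indep} and a positive multiple $m$ of $n$.
Put $t_i=m$ for $i\in I$ and $t_i=1$ otherwise.

For each $\lambda\le\mu$ choose $r_\lambda$ elements of $V_\tau$ of value $\lambda$ whose classes are
independent over $\C(Z)$. Call all the chosen elements $f_1,f_2,\ldots$.
If $h_j\in V_\tau(t)$ are not all zero, then $\sum_jh_jf_j\notin R_{>\mu}$.
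Indeed, let $\lambda$ be the least value of an $f_j$ with $h_j\ne0$. Nonzero $h_j$ remain nonzero
on $Z$, so the sum has a nonzero class in $R_{\ge\lambda}/R_{>\lambda}$.

These sums lie in $V_\tau(t')$, where $t_i'=s+m$ for $i\in I$ and $t_i'=s+n$ otherwise.
By Lemma \ref{concave},
$$m^k\sum_{\lambda\le\mu}r_\lambda\le\rho(t')\le\Bigl(\frac{s+m}{s}\Bigr)^k\eta\,\rho(s,\ldots,s).$$
Divide by $m^k$ and let $m\to\infty$.
\end{proof}

\subsection{A minimization problem}
For a valuation $v$ and a family $\bb=(\bb_\tau)$ of bases of the spaces $V_\tau$, define
\begin{equation}\label{psi}
\Psi(v,\bb)=A(v)+\sum_\tau\theta_\tau\log\sum_{b\in\bb_\tau}e^{-v(b)/\sigma}.
\end{equation}
The pair $(v,\bb)$ determines a probability distribution on each $\bb_\tau$:
\begin{equation}\label{gibbs}
w_{\tau,b}=e^{-v(b)/\sigma}\Big/\sum_{b'\in\bb_\tau}e^{-v(b')/\sigma}.
\end{equation}

\begin{lem}\label{min}
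The function $\Psi$ attains its minimum over all pairs $(v,\bb)$.
\end{lem}
\begin{proof}
As $1\in V_\tau$, some $b\in\bb_\tau$ has $v(b)=0$. Hence a monomial valuation with weights $a$ satisfies
\begin{equation}\label{coercive}
\Psi(v,\bb)\ge A(v)\ge\sum_ia_i.
\end{equation}
By (V2) and Lemma \ref{finite}, we are minimizing finitely many continuous functions, each on a
closed orthant. Each attains its minimum by \eqref{coercive}.
\end{proof}

\begin{prop}\label{point}
If $(v,\bb)$ minimizes $\Psi$, then the centre of $v$ is a point.
\end{prop}
\begin{proof}
Suppose that the centre $Z$ has dimension $k\ge1$. Present $v$ by positive weights
$a_1,\ldots,a_c$ at a stratum $F\subset Y$, so that $\pi(F)=Z$. The case $c=0$ is included.

\smallskip\noindent{\bf Step 1: a second order of vanishing.}
For each $\tau$ and $\lambda$, choose $r_\lambda$ elements of $W_\lambda$ that are independent over
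$\C(Z)$, and express a $\C$-basis of $W_\lambda$ in terms of them. This involves finitely many
coefficients in $\C(Z)$. Take $p\in F$ so general that
\begin{itemize}
\item $p$ lies on no component of the snc divisor other than $E_1,\ldots,E_c$;
\item $Z$ is smooth at $\pi(p)$, and $F\to Z$ is smooth at $p$;
\item all the above coefficients are regular at $\pi(p)$.
\end{itemize}
Choose $y_1,\ldots,y_k\in R$ restricting to local coordinates of $Z$ centred at $\pi(p)$.
Then $u_1,\ldots,u_c,y_1,\ldots,y_k$ extend to local coordinates of $Y$ at $p$.

For $0\ne f\in R$, let $\ini(f)$ be the part of weight $v(f)$ in its expansion at $p$.
Let $\nu(f)$ be the least total degree in $y$ of a monomial of $\ini(f)$.
Define $v_\varepsilon$ by giving $u_i$ weight $a_i$ and each $y_j$ weight $\varepsilon$.
The weights of monomials for $v$ form a discrete set. So for each $f$ and all small $\varepsilon>0$,
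\begin{equation}\label{pert}
v_\varepsilon(f)=v(f)+\varepsilon\nu(f),\qquad A(v_\varepsilon)=A(v)+k\varepsilon.
\end{equation}

\smallskip\noindent{\bf Step 2: new bases.}
Fix $\tau$. If $h\in R$ has $v(h)=0$, then $\ini(h)$ is the pullback of $h|_Z$ to $F$, which is a
power series in $y$ alone. By the choice of $p$, the initial forms of all elements of $W_\lambda$
therefore lie in a $\C[[y]]$-module with $r_\lambda$ generators. For $m\ge1$, it follows that
the subspace $\{\nu\ge m\}$ of $W_\lambda$ has codimension at most
\begin{equation}\label{jets}
r_\lambda\dim_\C\C[[y]]/(y)^m=r_\lambda\binom{m+k-1}{k}.
\end{equation}
Choose a basis of each $W_\lambda$ compatible with these nested subspaces. Lifting all of them gives
a basis $\bb_\tau'$ of $V_\tau$. For every $\lambda$, it has $\dim(V_\tau\cap R_{\ge\lambda})$ members
of value at least $\lambda$, and no basis has more. Hence $\Psi(v,\bb')\le\Psi(v,\bb)$,
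so $(v,\bb')$ is also a minimizer.

\smallskip\noindent{\bf Step 3: the mean of $\nu$.}
Use the probabilities \eqref{gibbs} on $\bb_\tau'$.
Integrating Lemma \ref{key} against $\sigma^{-1}e^{-\mu/\sigma}d\mu$ gives
$$\sum_\lambda e^{-\lambda/\sigma}r_\lambda\le\frac{\eta}{s^k}\sum_\lambda e^{-\lambda/\sigma}\dim W_\lambda.$$
Together with \eqref{jets}, this yields
$$\Pr(\nu<m)\le\frac{\eta}{s^k}\binom{m+k-1}{k}\le\Bigl(\frac{m+k}{\kappa}\Bigr)^k,
\qquad\kappa:=s\,(k!/\eta)^{1/k}.$$
Since $k!\ge((k+1)/e)^k$, we have $\kappa\ge(k+1)s/(e\eta)$. Thus
\begin{align*}
\sum_{b\in\bb_\tau'}w_{\tau,b}\,\nu(b)
&=\sum_{m\ge1}\Pr(\nu\ge m)\ge\int_{k+1}^\infty\max\{0,1-(x/\kappa)^k\}\,dx\\
&\ge\frac{k\kappa}{k+1}-(k+1)\ge k\Bigl(\frac{s}{e\eta}-2\Bigr)>k\sigma
\end{align*}
by \eqref{slarge}. This holds for every $\tau$. By \eqref{pert}, the right derivative of
$\Psi(v_\varepsilon,\bb')$ at $\varepsilon=0$ is
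$$k-\frac1\sigma\sum_\tau\theta_\tau\sum_{b\in\bb_\tau'}w_{\tau,b}\,\nu(b)<0,$$
which contradicts minimality.
\end{proof}

\subsection{From a minimizer to a lattice point}

\begin{proof}[Proof of Theorem \ref{box}]
Let $\bb$ be the family of bases in a minimizing pair.

\smallskip\noindent{\bf Step 1: compactification.}
The quotient $X=(\mathbb P^1)^N/\Lambda_S$ is a projective $\Q$-factorial toric variety with torus $T$.
Its boundary divisors $D_\xi$ correspond to the primitive vectors
$\xi\in\operatorname{Hom}(L,\Z)$ on the $2N$ coordinate half-axes. For $0\ne f\in R$, the order of $f$
along $D_\xi$ is the minimum of $\langle x,\xi\rangle$ over the exponents $x$ of $f$.
To an axis-parallel box $P$ attach the $\R$-divisor
$$D_P=\sum_\xi h_\xi(P)D_\xi,\qquad h_\xi(P)=-\inf_{x\in P}\langle x,\xi\rangle.$$
It is additive under Minkowski sums, and ample if all sides of $P$ are positive.
Put $P_0=\prod_i[0,\gamma\bar d_i]$. Then $D_Q-D_{P_0}$ is ample.

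Take a projective log resolution $\pi:Y\to X$ of the boundary and of the divisors of all members of
$\bb$. As $X$ is $\Q$-factorial, there is an effective exceptional divisor $\Gamma$ such that $-\Gamma$
is $\pi$-ample \cite[Lemma 2.62]{KM}. Hence $\pi^*(D_Q-D_{P_0})-\varepsilon\Gamma$ is ample for
all small $\varepsilon>0$. Put $Y_T=\pi^{-1}(T)$.

\smallskip\noindent{\bf Step 2: a stratum over a point.}
On the monomial valuations of $Y_T$, minimize
$$\Psi_\varepsilon(v)=\Psi(v,\bb)-\varepsilon\sum_ia_i\ord_{E_i}\Gamma.$$
By \eqref{coercive}, minimizers exist for small $\varepsilon$, and their weights are uniformly bounded.
Present each by positive weights. Along some sequence $\varepsilon\to0$, the stratum $F$ is constant
and the weights converge. The limit minimizes $\Psi(\cdot,\bb)$ on $Y_T$, and hence among all
valuations by (V2). By Proposition \ref{point} its centre is a point. This centre contains $\pi(F)$.
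So $F$ lies in a fibre over $T$, and is closed in $Y$.

Fix a small $\varepsilon$ in this sequence. With the probabilities \eqref{gibbs} of its minimizer, set
$$\Delta=D_{P_0}+\frac1\sigma\sum_\tau\theta_\tau\sum_{b\in\bb_\tau}w_{\tau,b}\dv(b).$$
This divisor on $X$ is $\R$-linearly equivalent to $D_{P_0}$. It is effective, because the exponents
of $b\in\bb_\tau$ lie in $\prod_i[0,sd_i^\tau]$. For a prime divisor $E$ meeting $Y_T$, put
$$\ell(E)=A(E)-\ord_E(\pi^*\Delta+\varepsilon\Gamma).$$
If $E$ is a component of the snc divisor meeting $F$, then $\ell(E)$ is the derivative of
$\Psi_\varepsilon$ at the minimizer with respect to the weight of $E$. So $\ell(E)\ge0$,
with equality if $E\supset F$.

If some such $E$ has $\ell(E)=0$ and does not contain $F$, replace $F$ by a component of $F\cap E$,
and repeat. We end with a stratum $F$ of $E_1\cap\cdots\cap E_c$, still lying over a point of $T$,
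such that $\ell(E_i)=0$ for $i\le c$ and $\ell(E)>0$ for all other components $E$ meeting $F$.

\smallskip\noindent{\bf Step 3: lifting a section.}
Let $K_Y$ be the divisor of an invariant volume form of $T$. Its coefficient is $A(E)-1$ along each
$E$ meeting $Y_T$, and $-1$ along the strict transform of each $D_\xi$. Put
$$M=\pi^*(D_Q-\Delta)-\varepsilon\Gamma,\qquad D=K_Y+\lceil M\rceil+E_1+\cdots+E_c.$$
Then $M$ is ample, and $\ord_E(K_Y+M)=\ell(E)-1$ whenever $E$ meets $Y_T$.
In particular, $M$ is integral along each $E_i$. Thus $B=\lceil M\rceil-M+\sum_iE_i$ is snc with
coefficients in $[0,1]$, and $D-K_Y-B=M$.

The coefficient of $D$ is $0$ along each $E_i$. Along the other components meeting $F$ it is
$\lceil\ell(E)\rceil-1\ge0$. So the constant function $1$ defines a nonzero section of $D|_F$.
By Lemma \ref{lift}, there is a rational function $f\ne0$ with $\dv(f)+D\ge0$.

If $E$ is the strict transform of a prime divisor of $T$, then $\ell(E)\le1$, and so $\ord_ED\le0$.
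Hence $f\in R$. Along the strict transform of $D_\xi$, the coefficient of $D$ is at most
$\lceil h_\xi(Q)\rceil-1<h_\xi(Q)$. Every exponent $x\in L$ of $f$ therefore satisfies
$\langle x,\xi\rangle>-h_\xi(Q)$ for all $\xi$. This means that $x\in Q$.
\end{proof}

\section{Proofs of Theorem \ref{main1} and Theorem \ref{main2}}\label{sec:main}

Let $\omega_1,\ldots,\omega_N$ be positive weights. For a final segment $J$ of an ordering $\tau$, write
$$\omega(J)=\sum_{i\in J}\omega_i,\qquad c(\tau,J)=\sum_{i\in J}\omega_i(d_i^\tau-1).$$

\begin{prop}\label{greedy}
If $10\,c(\tau,J)\le\omega(J)$ for all $\tau$ and all final segments $J$, then every element of the
subgroup generated by $S$ is a subsum of $S$.
\end{prop}
\begin{proof}
We claim that some convex combination of the vectors $(d_i^\tau-1)_i$ has all entries at most $1/10$.
Otherwise, separation gives $\phi\in\R_{\ge0}^N$ with
$10\sum_i\phi_i(d_i^\tau-1)>\sum_i\phi_i$ for every $\tau$.
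Choose $\tau$ greedily, so that $\phi_i/\omega_i$ is nondecreasing. Then $\phi$ is a nonnegative
combination of the restrictions of $\omega$ to final segments of $\tau$.
The hypothesis now gives the opposite inequality, which proves the claim.

We may thus apply Theorem \ref{box} with $e\bar d_i\le11e/10<3$.
Let $g=\sum_ix_i^0g_i$ with $x^0\in\Z^N$. The box $(-1,2)^N-x^0$ contains some $x\in L$.
Then $x+x^0\in\{0,1\}^N$ represents $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The hypothesis forces $S$ to generate $G$. Take all $\omega_i=1$.
Given $\tau$ and $J$, let $H$ be generated by the terms with indices outside $J$.
Lemma \ref{orders} (a), applied in $G/H$, gives $c(\tau,J)\le\dd^*(G/H)$.
All terms outside $H$ have their indices in $J$, so $|J|\ge10\,\dd^*(G/H)$.
Hence Proposition \ref{greedy} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $S$ be zero-sum free. Put $C=10$ if all weights are $1$, and $C=11$ otherwise.
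We show by induction on $N$ that some ordering satisfies
\begin{equation}\label{goal}
\omega([N])\le C\,c(\tau,[N]).
\end{equation}
For $\omega_i=1$ and for $\omega_i=1/\ord(g_i)$, Lemma \ref{orders} then gives the two assertions.

Let $N\ge1$. It suffices to find $\tau$ and a nonempty final segment $J$ with
$\omega(J)\le C\,c(\tau,J)$. Indeed, reordering the earlier terms does not change $c(\tau,J)$,
and we may order them by the induction hypothesis.

Let $j$ be an index of least weight, and let $S'$ be $S$ with $g_j$ deleted.
If $g_j$ is not in the subgroup generated by $S'$, put $j$ last and take $J=\{j\}$.
Then $c(\tau,J)\ge\omega_j$, as needed.

Otherwise $-g_j$ lies in that subgroup, but it is not a subsum of $S'$.
By Proposition \ref{greedy}, there are an ordering $\tau'$ of $S'$ and a final segment $J'$ such that
$c'=c(\tau',J')$ satisfies $10c'>\omega(J')$. In particular $c'>0$, and hence $c'\ge\omega_j$.
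Append $j$ to $\tau'$ and to $J'$, obtaining $\tau$ and $J$. Then $c(\tau,J)\ge c'$ and
$\omega(J)<11c'$. If all weights are $1$, integrality gives $\omega(J)=|J'|+1\le10c'$.
This proves \eqref{goal}.
\end{proof}

\section{Simplex codes and the best constant}\label{sec:ex}

The extremal simplices of \cite{Hi} come from simplex codes, whose nonzero words all have the same
coordinate sum. This property also shows why a factor larger than $1$ is needed in
Theorem \ref{main1}. The following example is a form of a construction of Liu \cite{Li20}.

Let $q\equiv3\pmod4$ be prime, let $c\ge2$, and put $N=q^c-1$. Evaluating all nonzero linear forms on
$\F_q^c$ gives a code $\mathcal C\subset\F_q^N$, a repeated simplex code. With entries read in
$\{0,\ldots,q-1\}$, each nonzero word has the odd coordinate sum $q^c(q-1)/2$. Hence the lattice
$$L=\Bigl\{x\in\Z^N:x\bmod q\in\mathcal C,\ \sum_ix_i\text{ is even}\Bigr\}$$
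meets $[0,q-1]^N$ only in $0$. For $G=\Z^N/L\cong C_q^{N-c-1}\oplus C_{2q}$ we obtain
$$\dd(G)\ge N(q-1)=\dd^*(G)+c(q-1)-q>\dd^*(G).$$

Our constant $10$ is the integer just above $e/(3-e)$, and we do not expect it to be optimal.

\begin{problem}
Determine the supremum of $\dd(G)/\dd^*(G)$ over all nontrivial finite abelian groups.
\end{problem}

\end{document}
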